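# Hölder Continuity for $p$-Laplace Systems with Measurable Coefficients via Geometric Quasilinearization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of scalar equations of $p$-Laplace type, local or nonlocal, are Hölder continuous even when the coefficients are only measurable. For the corresponding systems with $p\ne2$, the De Giorgi method has given boundedness but not continuity. We study this problem by geometric quasilinearization (GQL), which Wu and Shu introduced for bound-preserving numerical schemes. A nonlinear bound on the range of the solution is replaced by linear constraints with a free auxiliary variable, and these are improved from one scale to the next.

For the fractional $p$-Laplace system we settle the problem completely. Weak solutions are Hölder continuous for all $0<s<1$ and $1<p<\infty$, in all dimensions, and for all symmetric measurable kernels comparable to the standard one. The estimates do not depend on the number of components, and they extend to locally bounded solutions of the parabolic system. For the local $p$-Laplace system with measurable coefficients in $\mathbb R^n$, we prove Hölder continuity for every ellipticity ratio when $(n-1)|p-2|<p$. This yields all $p>1$ in two dimensions and all $p>4/3$ in three.

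## 1. Introduction

Many variational problems for maps $u:\mathbb R^n\supset\Omega\to\mathbb R^N$ lead to systems whose components are coupled through one scalar diffusion weight. Two basic models are the fractional $p$-Laplace system

$$
\mathcal Lu(x):=2\,\mathrm{p.v.}\!\int_{\mathbb R^n}|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)k(x,y)\,dy=f(x),\tag{1.1}
$$

with $k$ comparable to $|x-y|^{-n-sp}$, and its local counterpart

$$
\operatorname{div}\big(|\nabla u|^{p-2}A(x)\nabla u^i\big)=0,\qquad 1\le i\le N,\tag{1.2}
$$

with $A$ bounded and uniformly elliptic. We assume no smoothness of $k$ or $A$. The first question of the regularity theory is the following.

- Is every weak solution Hölder continuous?

For $N=1$ the answer is yes. In the local case this is the theorem of De Giorgi [8] and its nonlinear extension [14]. For nonlocal equations it was proved by Kassmann [13] when $p=2$ and by Di Castro, Kuusi and Palatucci [10] for all $p$; see also [4, 6, 17], and [15] for the parabolic problem. For $p=2$ both systems decouple.

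General elliptic systems have discontinuous solutions [9], so any proof for $N>1$ must use the special structure. Uhlenbeck [19] and Tolksdorf [18] treated (1.2) with smooth coefficients by differentiating the system, which is impossible for measurable $A$. Energy estimates and Sobolev embedding give continuity only when $n$ is small compared with $p$. For (1.2) they require $p>n-\varepsilon$, where $\varepsilon$ depends on the ellipticity [12, Chapter 6].

The closest earlier work is that of Behn, Diening, Nowak and Scharle [1]. They extended De Giorgi's iteration to local and nonlocal systems and obtained local boundedness and the convex hull property; see also Meier [16]. Partial regularity for nonlocal systems is studied in [7]. To our knowledge, the question above has remained open for $N>1$ and $p\neq2$, in the nonlocal case even for $k=|x-y|^{-n-sp}$.

The difficulty already appears for a single component $v=u^1$ of a solution of (1.1). It solves a linear equation with the weight $|u(x)-u(y)|^{p-2}$, whereas the scalar theory needs a weight comparable to $|v(x)-v(y)|^{p-2}$. Where $v$ is within $\delta$ of its infimum, the other components may still oscillate by an amount of order one. The level set estimates therefore lose a power of $\delta$, and the scalar argument cannot absorb that loss.

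Our approach comes from numerical analysis. In the geometric quasilinearization of Wu and Shu [21], a nonlinear convex constraint is rewritten as a family of linear constraints. The family is indexed by auxiliary variables that do not depend on the solution and hence pass through sums, integrals and derivatives. We apply this to the convex hull of the values of $u$ on a small ball. Supporting halfspaces have long been used to prove that a convex set is invariant [20], and for quadratic growth Caffarelli [3] and Caffarelli and Dávila [5] shrink a ball containing the range by scalar Harnack estimates. Such estimates are not available for our weights.

The contributions of this paper are as follows.

- We show that the energy of the *whole vector* $u$, on the set where *one* linear constraint is nearly active, is controlled by the measure of a slightly larger such set.
- We prove Hölder continuity for (1.1) and for its parabolic version, for all $n,N,s,p$ (Theorems 4.2 and 4.3).
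- We show that the auxiliary variable can be chosen so that its constraint cuts off a cap that is rarely visited in comparison with its flatness (Lemma 3.2).
- We use this choice to prove Hölder continuity for (1.2) when $(n-1)|p-2|<p$ (Theorem 5.4). We do not settle the local problem for the remaining exponents.

Section 2 describes the systems, and Section 3 develops the geometric tools. Sections 4 and 5 treat the nonlocal and local problems, and Section 6 concludes. Throughout, $B_r$ is the ball of radius $r$ about the origin and $p'=p/(p-1)$. For a function $g$ we write
$$[\![g]\!]=g(x)-g(y),\qquad \bar g=\max\{g(x),g(y)\},$$
where both values are taken at the same time if $g$ depends on $t$.

## 2. Examples of systems with a common diffusion weight

Fix $1<p<\infty$, $0<s<1$ and $L\ge1$.

**Example 2.1 (Fractional $p$-Laplace system).** Let $k$ be measurable and symmetric, with
$$L^{-1}\le k(x,y)|x-y|^{n+sp}\le L,\tag{2.1}$$
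and let $f$ be bounded. Put $w=|[\![u]\!]|^{p-2}$, with $w=0$ where $[\![u]\!]=0$, and
$$\operatorname{Tail}(u;R)=\Big(R^{sp}\int_{|y|\ge R}|u(y)|^{p-1}|y|^{-n-sp}\,dy\Big)^{1/(p-1)}.$$
A weak solution of (1.1) in $\Omega$ is a map $u:\mathbb R^n\to\mathbb R^N$ in $W^{s,p}_{\rm loc}(\Omega)$ such that $\int|u|^{p-1}(1+|y|)^{-n-sp}dy<\infty$ and
$$\iint w\,[\![u]\!]\cdot[\![\psi]\!]\,k\,dx\,dy=\int f\cdot\psi\,dx\qquad\forall\psi\in C_c^\infty(\Omega;\mathbb R^N).$$

**Example 2.2 (Parabolic system).** Let $k$ and $f$ also depend measurably on $t$ in an interval $I$, with the same bounds, and consider
$$\partial_tu+\mathcal Lu=f\quad\text{in }\Omega\times I.\tag{2.2}$$
A locally bounded weak solution is a distributional solution that belongs to
$$L^p(I;W^{s,p}(\Omega'))\cap C(I;L^2(\Omega'))\cap L^\infty(\Omega'\times I)\qquad\forall\,\Omega'\Subset\Omega$$
and whose weighted integral in Example 2.1 is bounded in time.

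**Example 2.3 (Local $p$-Laplace system).** Let $n\ge2$, and let $A$ be a measurable matrix field with $\xi\cdot A\xi\ge L^{-1}|\xi|^2$ and $|A\xi|\le L|\xi|$. Weak solutions of (1.2) are taken in $W^{1,p}_{\rm loc}(\Omega;\mathbb R^N)$. Since $A$ is only measurable, it may depend on $u$ and $\nabla u$. In particular, (1.2) includes $\mathbb R^N$-valued $p$-harmonic maps for any measurable Riemannian metric comparable to the Euclidean one.

The following bound is essentially known [1, 16]. Appendix A proves it in the form we need.

**Lemma 2.4.** *If $u$ is a weak solution of (1.1) and $B_R\Subset\Omega$, then $\|u\|_{L^\infty(B_{R/2})}\le C(n,s,p,L)\,M(R)$, where*
$$M(R)=\Big(R^{-n}\int_{B_R}|u|^p\Big)^{1/p}+\operatorname{Tail}(u;R)+\big(R^{sp}\|f\|_\infty\big)^{1/(p-1)}.$$
*For (1.2) the same bound holds with $C=C(n,p,L)$ and with only the first term of $M(R)$.*

## 3. Geometric quasilinearization of the range

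A nonempty compact convex set $G\subset\mathbb R^N$ has the GQL representation
$$G=\{y:\varphi(y;\theta)\ge0\ \ \forall\theta\},\qquad \varphi(y;\theta):=\theta\cdot y-\min_{y_*\in G}\theta\cdot y_*.\tag{3.1}$$
Here $\theta$ is the free auxiliary variable. Suppose that $u$ takes values in $G$ on a ball. Then each $v=\varphi(u;\theta)$ is nonnegative there and solves a linear scalar equation, with the same weight for all $\theta$. Similarly, the nonlinear bound $\operatorname{diam}G\le M$ holds if and only if, for every unit vector $\theta$, the set $\theta\cdot G$ lies in an interval of length $M$.

### 3.1. A heuristic example

**Example 3.1.** Let $G$ be the unit disc. For $|\theta|=1$, the cap $G\cap\{\varphi<\delta\}$ has depth $\delta$ and width about $\sqrt\delta$. Its aspect ratio $\Lambda\approx\delta^{-1/2}$ is large, and the energy estimate for (1.2) will lose a power of $\Lambda$. However, the disc has about $\Lambda$ disjoint caps of this depth, so one of them has a preimage of measure $O(1/\Lambda)$. A square has only four corners, but the caps at a corner have bounded aspect ratio at every depth.

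### 3.2. Choice of the auxiliary variable

The next lemma covers both situations, for every convex set. It is used in Section 5.

**Lemma 3.2.** *Let $G\subset\mathbb R^N$ be compact and convex with $\operatorname{diam}G\le1$. Let $u:B_1\to G$ be measurable and $0<\ell\le1$. Then there exist $\theta$ with $|\theta|\le1$, a point $u_*\in G$ with $\varphi(u_*;\theta)=0$, and $\omega\in[\frac12(\ell/3)^N,1]$ such that, with*
$$\delta_*=\frac{\omega\ell}{2N^2},\qquad\Lambda=\frac{4N^{5/2}}\omega,$$
*we have*
$$|y-u_*|\le\Lambda\delta\quad\text{whenever }y\in G,\ \ \varphi(y;\theta)<\delta,\ \ \delta\ge\delta_*,\tag{3.2}$$
$$|\{x\in B_1:\varphi(u(x);\theta)<\delta_*\}|\le2\cdot3^N|B_1|\,\omega.\tag{3.3}$$

*Proof.* The proof has two steps.

**(i) Choice of a cube.** At most $(3/\ell)^N$ closed cubes $K$ of the grid of side $\ell$ meet $G$. Let $\Theta=[-1/N,1/N]^N$. Let $\Theta_K$ be the closed set of those $\theta\in\Theta$ for which $\varphi(\cdot;\theta)$ vanishes somewhere on $G\cap K$, and put $\omega(K)=|\Theta_K|/|\Theta|$. The sets $\Theta_K$ cover $\Theta$. Hence the cubes with $\omega(K)\ge\frac12(\ell/3)^N$ have total weight at least $\frac12$.

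Let $d_K$ be the distance to $K$ in the maximum norm. Each point lies in at most $3^N$ of the sets $\{d_K<\ell\}$. Therefore one of these heavier cubes satisfies
$$|\{x\in B_1:d_K(u(x))<\ell\}|\le2\cdot3^N|B_1|\,\omega(K).\tag{3.4}$$
Fix it, write $K=\prod_i[a_i,b_i]$, and set $\omega=\omega(K)$ and $\varepsilon=\omega/(2N^2)$.

**(ii) Choice of $\theta$.** We claim that some $\theta\in\Theta_K$ satisfies
$$\varphi(y;\theta)\ge\varepsilon\,d_K(y)\qquad\forall y\in G.\tag{3.5}$$
If (3.5) fails, then for some $i$ and some $y\in G$ either $\varphi(y;\theta)<\varepsilon(y_i-b_i)$ or $\varphi(y;\theta)<\varepsilon(a_i-y_i)$. This defines $2N$ relatively open subsets of $\Theta_K$.

Take $\theta$ in a subset of the first kind, so that $y_i>b_i$. Suppose that $\theta'=\theta-te_i\in\Theta_K$ with $t>0$, and choose $y'\in G\cap K$ with $\varphi(y';\theta')=0$. Then
$$0\le\theta'\cdot(y-y')\le\varphi(y;\theta)-t(y_i-b_i)<(\varepsilon-t)(y_i-b_i),$$
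so $t<\varepsilon$. Thus the subset meets every line parallel to $e_i$ in a set of diameter at most $\varepsilon$, and its measure is at most $\frac12N\varepsilon|\Theta|$. The second kind is symmetric. Together the $2N$ subsets have measure at most $N^2\varepsilon|\Theta|=\frac12|\Theta_K|$, which proves the claim.

Choose $u_*\in G\cap K$ with $\varphi(u_*;\theta)=0$. Since $\delta_*=\varepsilon\ell$, (3.4) and (3.5) give (3.3). If $y\in G$, $\varphi(y;\theta)<\delta$ and $\delta\ge\varepsilon\ell$, then $|y-u_*|\le\sqrt N(\delta/\varepsilon+\ell)\le\Lambda\delta$. ∎

### 3.3. Tools from analysis

We use three standard facts; see [12, Lemmas 6.1 and 7.1] and [11].

- **(T1)** Let $E\ge0$ be bounded on $[\tau_1,\tau_2]$. If $E(\tau)\le\frac12E(\tau')+D(\tau'-\tau)^{-\gamma}$ for all $\tau<\tau'$ in this interval, then $E(\tau_1)\le C(\gamma)D(\tau_2-\tau_1)^{-\gamma}$.
- **(T2)** Let $b>1$, $\nu>0$ and $a_j\ge0$. If $a_{j+1}\le Db^ja_j^{1+\nu}$ and $Da_0^\nu\le b^{-1/\nu}$, then $a_j\to0$.
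- **(T3)** For $0<s\le1$ there is $\kappa=\kappa(n,s,p)>1$ such that $W^{s,p}(B_r)$ embeds in $L^{\kappa p}(B_r)$, uniformly for $\frac12\le r\le2$.

## 4. Geometric quasilinearization for nonlocal systems

We work with (2.2), which contains (1.1) as its stationary case. No constant in this section depends on $N$. Set
$$\beta=\min\{1,p-1\},\qquad m=\max\{2,p\}.$$

### 4.1. Improvement of one linear constraint

Let $u$ be a locally bounded weak solution of (2.2), with $B_2\Subset\Omega$ and $[-1,0]\subset I$. Write $d\mu=k\,dx\,dy\,dt$ on $B_2\times B_2\times(-1,0]$, and collect the exterior interactions in
$$F(x,t)=f(x,t)-2\int_{|y|\ge2}w\,[\![u]\!]\,k\,dy,\qquad x\in B_1.$$
Let $\Psi\in C^1(\mathbb R^N)$ have a locally Lipschitz gradient, and let $\xi(x,t)$ be Lipschitz and vanish for $x\notin B_1$. Then
$$\Big[\int\xi\,\Psi(u)\,dx\Big]_{t_1}^{t_2}+\int_{\{t_1<t<t_2\}}w\,[\![u]\!]\cdot[\![\xi\nabla\Psi(u)]\!]\,d\mu=\int_{t_1}^{t_2}\!\!\int\big(\Psi(u)\partial_t\xi+\xi F\cdot\nabla\Psi(u)\big)\,dx\,dt.\tag{4.1}$$
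This is the usual chain rule. To obtain it, mollify the equation in time and test with $\xi\nabla\Psi(u^\epsilon)$. These test functions converge weakly in $L^p(W^{s,p})$, while the mollified operator converges strongly in the dual space.

Fix a Lipschitz probability density $\chi$ supported in $B_{1/2}$.

**Lemma 4.1.** *There is $\varepsilon_0=\varepsilon_0(n,s,p,L)>0$, and for each $F_0$ there are $T,\delta_0\in(0,1)$ depending only on $n,s,p,L,F_0$, with the following property. Let $v=\theta\cdot u+c$, where $|\theta|=1$ and $c\in\mathbb R$, and let $0<\delta\le\delta_0$. Assume that*

- *$|u|\le1$ and $0\le v\le1$ in $B_2\times(-1,0]$, and $\int v(\cdot,0)\chi\,dx\ge\frac12$;*
- *in $B_1\times(-1,0]$ we have $|F|\le F_0$, and $\theta\cdot F\ge-\varepsilon_0$ wherever $v<\delta$.*

*Then $v\ge\delta/2$ a.e. in $B_{1/2}\times(-T/2,0]$.*

*Proof.* We take $\delta_0\le\frac1{16}$. The constants $C$ and the exponents $\gamma$ may increase from line to line, but they do not depend on $\delta$. There are five steps.

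**(i) Positivity in measure.** Let $\eta(x)$ be a cutoff between $B_{1/2}$ and $B_1$. Since $|u|\le1$,
$$w\,[\![u]\!]\cdot[\![\eta^pu]\!]\ge\bar\eta^p|[\![u]\!]|^p-p\,\bar\eta^{p-1}|[\![u]\!]|^{p-1}|[\![\eta]\!]|\ge\tfrac12\bar\eta^p|[\![u]\!]|^p-C|[\![\eta]\!]|^p.$$
Thus (4.1) with $\Psi=|u|^2/2$ and $\xi=\eta^p$ gives $\int\bar\eta^p|[\![u]\!]|^pd\mu\le C$. Next take $\Psi(u)=v$ and $\xi=\chi$. We have $\bar\eta=1$ wherever $[\![\chi]\!]\ne0$, so Hölder's inequality gives
$$\Big|\int\big(v(\cdot,t)-v(\cdot,0)\big)\chi\,dx\Big|\le C|t|^{1/p}.$$
Fix $T$ with $CT^{1/p}\le\frac14$. Since $v\le1$, it follows that
$$|\{x\in B_2:v(x,t)\ge\tfrac18\}|\ge\frac1{8\|\chi\|_\infty}\qquad\text{for }-T\le t\le0.\tag{4.2}$$

**(ii) The scalar energy estimate.** For $\frac12\le\tau\le1$ put
$$D_\tau=B_\tau\times(-\tau T,0],\qquad Z_\tau=D_\tau\cap\{v<\tau\delta\},\qquad a(\tau)=|Z_\tau|.$$
Let $P_\tau$ be the set of $(x,y,t)\in B_2\times B_2\times(-1,0]$ such that $(x,t)$ or $(y,t)$ lies in $Z_\tau$, and put
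$$E(\tau)=\int_{P_\tau}|[\![u]\!]|^p\,d\mu<\infty.$$
Fix $\tau<\tau'$ in $[\frac12,1]$ and let $h=\tau'-\tau$. Choose a cutoff $0\le\eta\le1$ that equals $1$ on $D_\tau$, vanishes outside $D_{\tau'}$ for $t\le0$, and satisfies $|\nabla\eta|+|\partial_t\eta|\le C/h$. Define
$$g=\tau'-v/\delta,\qquad z=g_+,\qquad\zeta=\eta z.$$
Then $0\le z\le1$ and $|[\![z]\!]|\le|[\![u]\!]|/\delta$. Also $\zeta\ge h$ on $Z_\tau$ and $\zeta=0$ off $Z_{\tau'}$. We use the finite quantities
$$X=\sup_t\int\zeta^2dx,\qquad Y=\frac1\delta\iint\eta^2z\,dx\,dt,\qquad Q=\int_{P_{\tau'}}w\,\bar\eta^2[\![z]\!]^2d\mu,$$
$$R=\int_{P_{\tau'}}w\,\bar\eta\,|[\![z]\!]|\,|[\![\eta]\!]|\,d\mu,\qquad W=\int_{P_{\tau'}}|[\![\eta]\!]|^pd\mu\le Ch^{-p}a(\tau').$$

Apply (4.1) with $\Psi=z^2/2$, $\xi=\eta^2$ and $t_1=-T$. The integrand of the diffusion term is $w[\![g]\!][\![\eta^2z]\!]$. It vanishes off $P_{\tau'}$, and
$$[\![g]\!][\![\eta^2z]\!]\ge\bar\eta^2[\![z]\!]^2-2\bar\eta\,|[\![z]\!]|\,|[\![\eta]\!]|+g_-(y)(\eta^2z)(x)+g_-(x)(\eta^2z)(y),$$
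where $g_-=z-g\ge0$.

If $(x,t)\in Z_{\tau'}$ and $v(y,t)\ge\frac18$, then $g_-(y)\ge1/(16\delta)$ and $\frac1{16}\le|[\![u]\!]|\le2$. So $wk$ is bounded below for such pairs. By (4.2), the last two terms contribute at least $2\varepsilon_0\delta^{-1}\int\eta^2z\,dx$ at each time, for some $\varepsilon_0(n,s,p,L)>0$. This defines $\varepsilon_0$. The source term is $-\delta^{-1}\eta^2z\,\theta\cdot F\le\varepsilon_0\delta^{-1}\eta^2z$, and it is absorbed. Varying $t_2$, we obtain
$$X+Y+Q\le C\big(R+h^{-1}a(\tau')\big).\tag{4.3}$$

**(iii) The energy of the whole vector.** Apply (4.1) with $\Psi=z^m|u|^2/2$ and $\xi=\eta^m$. Then
$$\xi\nabla\Psi(u)=\zeta^mu-\frac m{2\delta}H\theta,\qquad H:=\eta^mz^{m-1}|u|^2,\qquad0\le H\le\eta^2z.$$
The diffusion integrand is $w[\![u]\!]\cdot[\![\zeta^mu]\!]+\frac m2w[\![g]\!][\![H]\!]$, which again vanishes off $P_{\tau'}$. Since $|u|\le1$ and $g_-H=0$,
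$$[\![u]\!]\cdot[\![\zeta^mu]\!]\ge\bar\zeta^m|[\![u]\!]|^2-m\,\bar\zeta^{m-1}|[\![u]\!]|\big(\bar\eta|[\![z]\!]|+|[\![\eta]\!]|\big),$$
$$[\![g]\!][\![H]\!]\ge[\![z]\!][\![H]\!]\ge-|[\![z]\!]|\big(2\bar\eta\,\bar\zeta^{m-1}|[\![u]\!]|+m\bar\eta^2|[\![z]\!]|+m\bar\eta|[\![\eta]\!]|\big).$$
We have $\bar\zeta\le1$, $2(m-1)\ge m$ and $p'(m-1)\ge m$. By Young's inequality, the diffusion integrand is therefore at least
$$\tfrac12\bar\zeta^m|[\![u]\!]|^p-C\big(w\bar\eta^2[\![z]\!]^2+w\bar\eta|[\![z]\!]||[\![\eta]\!]|+|[\![\eta]\!]|^p\big).$$
The right side of (4.1) is at most $C(h^{-1}a(\tau')+Y)$, and $\bar\zeta\ge h$ on $P_\tau$. Together with (4.3), this gives
$$h^mE(\tau)\le C\big(R+h^{-p}a(\tau')\big).\tag{4.4}$$

**(iv) Closing the estimates.** Suppose first that $p\le2$. Then $w|[\![z]\!]|^{2-p}\le\delta^{p-2}$, and hence
$$w\,\bar\eta\,|[\![z]\!]|\le\big(w\bar\eta^2[\![z]\!]^2\big)^{1/p'}\delta^{(p-2)/p}.$$
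Thus $R\le Q^{1/p'}(\delta^{p-2}W)^{1/p}$. By (4.3) and Young's inequality, $R\le C\delta^{p-2}h^{-p}a(\tau')$.

Suppose next that $p>2$. Hölder's inequality gives $R^2\le Q\,E(\tau')^{1-2/p}W^{2/p}$, so (4.3) implies
$$R\le C\big(E(\tau')^{1-2/p}W^{2/p}+h^{-1}a(\tau')\big).$$
Inserting this in (4.4) yields $E(\tau)\le\frac12E(\tau')+Ch^{-\gamma}a(\tau')$ for all $\tau<\tau'$. Since $a$ is nondecreasing, (T1) gives $E(\tau)\le Ch^{-\gamma}a(\tau')$.

In both cases, therefore, $E(\tau)\le Ch^{-\gamma}\delta^{\beta-1}a(\tau')$ for all $\tau<\tau'$. Assume now that $\tau''=\tau'+h\le1$. Applying this bound to the pair $(\tau',\tau'')$ and using the estimates for $R$, we find
$$E(\tau')+R\le Ch^{-\gamma}\delta^{\beta-1}a(\tau'').\tag{4.5}$$

**(v) Iteration.** We derive two recurrences. Since $Y\ge h\,a(\tau)/\delta$, (4.3) and (4.5) give
$$a(\tau)\le Ch^{-\gamma}\delta^\beta a(\tau'').\tag{4.6}$$
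Since $|[\![\zeta]\!]|\le|[\![u]\!]|/\delta+|[\![\eta]\!]|$ and $[\![\zeta]\!]=0$ off $P_{\tau'}$, they also give
$$X+\int\|\zeta(\cdot,t)\|^p_{W^{s,p}(B_2)}dt\le Ch^{-\gamma}\delta^{-p-1}a(\tau'').$$
Let $a_t$ be the measure of the slice of $Z_\tau$ at time $t$. Then $a_t\le h^{-2}X$, and $a_t^{1/\kappa}\le Ch^{-p}\|\zeta(\cdot,t)\|^p_{W^{s,p}(B_2)}$ by (T3). Integrating $a_t=a_t^{1-1/\kappa}a_t^{1/\kappa}$ in time, we get
$$a(\tau)\le Ch^{-\gamma}\delta^{-2(p+1)}a(\tau'')^{2-1/\kappa}.\tag{4.7}$$

Define $\vartheta\in(0,1)$ by $(1-\vartheta)\beta-2\vartheta(p+1)=\beta/2$. Raise (4.6) to the power $1-\vartheta$ and (4.7) to the power $\vartheta$, and multiply. With $\nu=\vartheta(1-1/\kappa)>0$, the result is
$$a(\tau)\le Ch^{-\gamma}\delta^{\beta/2}a(\tau'')^{1+\nu}.$$
For $a_j=a(\frac12+2^{-j-1})$ this reads $a_{j+1}\le C\delta^{\beta/2}2^{\gamma j}a_j^{1+\nu}$, and $a_0\le|B_1|$. If $\delta_0$ is small, (T2) gives $a(\frac12)=0$. ∎

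**Remark (Role of nonlocality).** The term $Y$ is the familiar "good term" of nonlocal De Giorgi theory [4, 6]. Because of step (iii), it yields the recurrence (4.6), which is linear in the measure and has a small factor. This factor compensates for any fixed power of $\delta$ lost in (4.7).

### 4.2. From linear constraints to Hölder continuity

**Theorem 4.2.** *Let $n,N\ge1$, $0<s<1$ and $1<p<\infty$. There are $\alpha\in(0,1)$ and $C$, depending only on $n,s,p,L$, with the following property. Let $u$ be a weak solution of (2.2) in $B_4\times(-2,0]$ with $|u|\le1$ and $|f|\le1$ there, and with $\operatorname{Tail}(u(\cdot,t);4)\le1$ for a.e. $t$. Then*
$$\|u\|_{C^\alpha(B_1\times(-1,0])}\le C.$$
*Consequently, every locally bounded weak solution of (2.2) is locally Hölder continuous.*

*Proof.* Translate an arbitrary point of $B_1\times(-1,0]$ to the origin. We shall choose $q\le\frac14$, $r_0\le1$ and $\alpha\in(0,1)$ subject to
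$$\alpha(p-1)\le sp/2,\qquad q^{-\alpha}\le2,\qquad 2r_0^{sp}\le1.\tag{4.8}$$
Put
$$r_j=r_0q^j,\qquad M_j=2q^{\alpha j},\qquad T_j=r_j^{sp}M_j^{2-p},\qquad\mathcal C_j=B_{2r_j}\times(-T_j,0].$$
By (4.8), $T_0\le1$ and $T_{j+1}\le q^{sp/2}T_j$.

We claim that for every unit vector $\theta$ there are nested closed intervals $I_j(\theta)$ of length $M_j$ such that
$$\theta\cdot u\in I_j(\theta)\quad\text{a.e. in }\mathcal C_j.\tag{4.9}$$
We take $I_0(\theta)=[-1,1]$, for which the inclusion holds on all of $B_2\times(-1,0]$. Assume the claim up to the index $j$, for all $\theta$.

**(i) Rescaling.** Since (4.9) holds for every $\theta$, the essential range of $u$ on $\mathcal C_i$ has diameter at most $M_i$ for $i\le j$. Pick $u_0$ in the essential range on $\mathcal C_j$ and set
$$\tilde u(x,t)=\big(u(r_jx,T_jt)-u_0\big)/M_j.$$
Then $|\tilde u|\le1$ on $B_2\times(-1,0]$. The map $\tilde u$ solves (2.2) with a kernel satisfying (2.1) and a source bounded by $r_j^{sp}M_j^{1-p}\le r_0^{sp}$. Below, $w$ and $F$ refer to $\tilde u$.

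Fix $\theta$, and let $v=(\theta\cdot u(r_jx,T_jt)-\min I_j(\theta))/M_j$. Then $0\le v\le1$ on $B_2\times(-1,0]$. After replacing $(v,\theta)$ by $(1-v,-\theta)$ and reflecting the intervals if necessary, we have $\int v(\cdot,0)\chi\ge\frac12$.

**(ii) The exterior interactions.** Let $x\in B_1$ and $2\le|y|<2/r_j$. Let $i\le j$ be the largest index with $r_j|y|<2r_i$, and let $i=0$ if there is none. Then $M_i/M_j\le(|y|/q)^\alpha$. The diameter bound and the inclusion $I_j\subset I_i$ give
$$|\tilde u(x,t)-\tilde u(y,t)|\le(|y|/q)^\alpha\le2|y|^\alpha,\qquad v(y,t)\ge1-(|y|/q)^\alpha.$$
By the tail assumption, the region $|y|\ge2/r_j$ contributes at most $Cr_j^{sp}M_j^{1-p}\le Cr_0^{sp}$ to $|F|$. Hence (4.8) implies $|F|\le F_0$, with $F_0$ depending only on $n,s,p,L$.

Moreover, $w[\![v]\!]_+\le|[\![\tilde u]\!]|^{(p-2)_+}[\![v]\!]_+^\beta$. So wherever $v(x,t)<\delta$,
$$\theta\cdot F\ge-Cr_0^{sp}-C\int_{|y|\ge2}\frac{|y|^{\alpha(p-2)_+}\big(\delta+(|y|/q)^\alpha-1\big)^\beta}{|y|^{n+sp}}\,dy.\tag{4.10}$$
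The integrand is at most $C|y|^{-n-sp/2}$. For fixed $q$, the integral therefore tends to zero as $(\delta,\alpha)\to0$.

**(iii) Choice of the constants.** The number $F_0$ determines $T$ and $\delta_0$ in Lemma 4.1. Fix $q\le\frac14$ with $q^{sp/2}\le T/2$. Then choose $r_0$, $\delta\le\delta_0$ and $\alpha$ so small that (4.8) holds and the right side of (4.10) is at least $-\varepsilon_0$. Finally, decrease $\alpha$ until $q^\alpha\ge1-\delta/2$. These choices do not depend on $j$ or $\theta$.

Lemma 4.1 gives $\delta/2\le v\le1$ on $B_{1/2}\times(-T/2,0]$, which contains the rescaled $\mathcal C_{j+1}$. So $I_j(\theta)$ has a subinterval of length $M_{j+1}$ that satisfies (4.9) on $\mathcal C_{j+1}$. This completes the induction.

The essential oscillation of $u$ on $\mathcal C_j$ is thus at most $2q^{\alpha j}$, while $T_j\ge cq^{(sp+\alpha)j}$. The vertex was arbitrary, so the estimate follows with the exponent $\alpha/\max\{1,sp+\alpha\}$. The last assertion follows by applying it to $M^{-1}u(x_0+Rx,\,t_0+R^{sp}M^{2-p}t)$ with suitable $M$ and small $R$. ∎

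**Theorem 4.3.** *Let $n,N\ge1$, $0<s<1$ and $1<p<\infty$. Every weak solution of (1.1) is locally Hölder continuous. If $B_{8R}\Subset\Omega$, then*
$$\|u\|_{L^\infty(B_R)}+R^\alpha[u]_{C^\alpha(B_R)}\le C\,M(8R),$$
*where $M$ is defined in Lemma 2.4, and $\alpha>0$ and $C$ depend only on $n,s,p,L$.*

*Proof.* Rescale to $R=1$ and divide $u$ by a large multiple of $M(8)$. By Lemma 2.4, the resulting map is a time-independent solution satisfying the hypotheses of Theorem 4.2. ∎

## 5. Geometric quasilinearization for local systems

The term $Y$ has no local counterpart. We replace it by the freedom to choose $\theta$, which requires the precise dependence of the estimates on the shape of the cap.

In this section $u$ is a weak solution of (1.2), so it is locally bounded by Lemma 2.4. Set
$$\lambda=(n-1)|p-2|/p.$$
Let $v=\theta\cdot u+c$ with $|\theta|\le1$, and let $\delta>0$ and $\Lambda\ge1$. We say that $v$ satisfies the *$(\delta,\Lambda)$ cap condition* on a ball $B\Subset\Omega$ if $v\ge0$ on $B$ and, for some $u_*\in\mathbb R^N$,
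$$|u-u_*|\le\Lambda\delta\quad\text{a.e. on }B\cap\{v<\delta\}.$$

### 5.1. Estimates in a cap

**Lemma 5.1.** *Assume the $(\delta,\Lambda)$ cap condition on $B$. Let $z=(t-v/\delta)_+$ with $0<t\le1$, and let $\eta\ge0$ be Lipschitz and vanish outside $B$. Then*
$$\int\eta^p|\nabla(z^2)|^p\le C(p,L)\,\Lambda^{|p-2|}\int_{\{z>0\}}|\nabla\eta|^p.$$

*Proof.* The map $U=(u-u_*)/\delta$ also solves (1.2). In $B$ we have $0\le z\le1$ and $|\nabla z|\le|\nabla U|$, and $|U|\le\Lambda$ where $z>0$. Put $w=|\nabla U|^{p-2}$, with $w=0$ where $\nabla U=0$, and
$$Q=\int w|\nabla z|^2\eta^p,\qquad E=\int|\nabla U|^pz^2\eta^p,\qquad W=\int_{\{z>0\}}|\nabla\eta|^p.$$
Testing with $\theta z\eta^p$ gives
$$Q\le C\int w|\nabla z|\,z\,\eta^{p-1}|\nabla\eta|.\tag{5.1}$$
Testing with $Uz^2\eta^p$ gives $E\le C\Lambda\int|\nabla U|^{p-1}(z|\nabla z|\eta^p+z^2\eta^{p-1}|\nabla\eta|)$. By Young's inequality,
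$$E\le C(\Lambda^2Q+\Lambda^pW).\tag{5.2}$$

Let $p\ge2$. Then (5.1), Hölder's inequality and (5.2) yield
$$Q\le CE^{1-2/p}W^{2/p}\le CQ^{1-2/p}(\Lambda^{p-2}W)^{2/p}+C\Lambda^{p-2}W.$$
Hence $Q\le C\Lambda^{p-2}W$. This suffices, because $|\nabla z|^p\le w|\nabla z|^2$.

Let $p<2$. Then $w|\nabla z|\le(w|\nabla z|^2)^{1/p'}$, so (5.1) gives $Q\le CW$, and (5.2) gives $E\le C\Lambda^2W$. Since $z^p\le z^{2-p}$, Hölder's inequality shows that
$$\int\eta^pz^p|\nabla z|^p\le Q^{p/2}E^{1-p/2}\le C\Lambda^{2-p}W.\qquad∎$$

The next proof selects good spheres in order to replace the dimension $n$ by $n-1$, an idea used by Bella and Schäffner [2] for nonuniformly elliptic equations.

**Lemma 5.2.** *There is $c_0=c_0(n,p,L)>0$ with the following property. If the $(\delta,\Lambda)$ cap condition holds on $B_1$ and $|B_1\cap\{v<\delta\}|\le c_0\Lambda^{-\lambda}$, then $v\ge\delta/2$ a.e. in $B_{1/2}$.*

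*Proof.* Put
$$\Gamma=\Lambda^{|p-2|/p},\qquad z_j=(\tfrac12+2^{-j-1}-v/\delta)_+,\qquad b_j=4c_0(16^j\Gamma)^{-(n-1)}.$$
Let $a_j(r)$ be the surface measure of $\partial B_r\cap\{z_j>0\}$. Ignoring null sets of radii, we construct decreasing sets $\mathcal R_j\subset(\frac12,1)$ such that
$$|\mathcal R_j|\ge\tfrac18+2^{-j-3},\qquad a_j\le b_j\ \text{ on }\mathcal R_j.$$
Chebyshev's inequality provides $\mathcal R_0$.

Given $\mathcal R_j$, choose $\rho$ so that $S=\mathcal R_j\cap(\rho,1)$ has measure $2^{-j-5}$, and let
$$\eta(x)=|S\cap(|x|,\infty)|/|S|.\tag{5.3}$$
Then $\eta=1$ on $B_\rho$, and $|\nabla\eta|=2^{j+5}\mathbf 1_S(|x|)$. Lemma 5.1 gives $\int_{B_\rho}|\nabla(z_j^2)|^p\le C2^{jp}\Gamma^pb_j$. By removing from $\mathcal R_j\setminus S$ a set of measure at most $2^{-j-5}$, we obtain a set $\mathcal R_{j+1}$ of the required measure on which
$$\int_{\partial B_r}|\nabla(z_j^2)|^p\le C2^{j(p+1)}\Gamma^pb_j.$$
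For these radii, Hölder's inequality gives $\|z_j^2\|_{W^{1,1}(\partial B_r)}\le C4^j\Gamma b_j$.

The space $W^{1,1}(\partial B_r)$ embeds in $L^{(n-1)/(n-2)}$, or in $L^\infty$ if $n=2$. Also $z_j\ge2^{-j-2}$ where $z_{j+1}>0$. So either $a_{j+1}(r)=0$ or
$$a_{j+1}(r)^{\frac{n-2}{n-1}}\le C16^j\Gamma b_j\le Cc_0^{\frac1{n-1}}\,b_{j+1}^{\frac{n-2}{n-1}}.$$
Choose $c_0$ with $Cc_0^{1/(n-1)}\le\frac12$. Then $a_{j+1}(r)\le b_{j+1}$; for $n=2$ the second alternative is impossible. This completes the construction.

The set $\mathcal R=\bigcap_j\mathcal R_j$ has measure at least $\frac18$, and $z=(\frac12-v/\delta)_+$ vanishes on $\partial B_r$ for $r\in\mathcal R$. Let $\rho$ divide $\mathcal R$ into two parts of equal measure, and use (5.3) with $S=\mathcal R\cap(\rho,1)$. Lemma 5.1 shows that $z^2$ is constant in $B_\rho$. It vanishes on a subset of positive measure, so $z=0$ in $B_\rho$. ∎

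### 5.2. Shrinking the convex hull

Let $G_r$ be the closed convex hull of the essential range of $u$ on $B_r$.

**Lemma 5.3.** *Assume that $\lambda<1$, $B_2\Subset\Omega$ and $\operatorname{diam}G_2\le1$. There is $d=d(n,N,p,L)>0$ such that either $\operatorname{diam}G_{1/2}\le\frac12$, or some point of $G_2$ has distance at least $d$ from $G_{1/2}$.*

*Proof.* Since $\lambda<1$, there is $\omega_0\in(0,1)$ such that
$$2\cdot3^N|B_1|\,\omega\le c_0(4N^{5/2}/\omega)^{-\lambda}\qquad\text{for }0<\omega\le\omega_0.\tag{5.4}$$
Put $\Lambda_0=4N^{5/2}/\omega_0$. Below we choose $\sigma\in(0,1)$ and then an integer $J$, both depending only on $n,N,p,L$. Apply Lemma 3.2 with $G=G_2$ and $\ell=2^{-J}\sigma$, and set $v=\varphi(u;\theta)$. By (3.2), the $(\delta,\Lambda)$ cap condition holds on $B_2$ for all $\delta\ge\delta_*$, and in particular for all $\delta\ge\ell$. We distinguish three cases.

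**(i) $\omega\le\omega_0$.** By (3.3), (5.4) and Lemma 5.2, we have $v\ge\delta_*/2$ in $B_{1/2}$.

**(ii) $\omega>\omega_0$ and $|B_1\cap\{v\ge\sigma\}|<\sigma|B_1|$.** Now $\Lambda\le\Lambda_0$, so
$$\int_{B_1}|u-u_*|^p\le|B_1|\big((\Lambda_0\sigma)^p+\sigma\big).$$
Fix $\sigma$ so small that Lemma 2.4, applied to $u-u_*$, gives $|u-u_*|\le\frac14$ in $B_{1/2}$. Then $\operatorname{diam}G_{1/2}\le\frac12$.

**(iii) $\omega>\omega_0$ and $|B_1\cap\{v\ge\sigma\}|\ge\sigma|B_1|$.** Here the aspect ratio is bounded and De Giorgi's classical argument applies. Put $\delta_i=2^{-i}\sigma$. For some $0\le i<J$, the set $B_1\cap\{\delta_{i+1}<v<\delta_i\}$ has measure at most $|B_1|/J$. Let
$$g=\min\{(1-v/\delta_i)_+^2,\tfrac14\}.$$
In $B_1$, the gradient of $g$ vanishes a.e. off that set, and $\int_{B_1}|\nabla g|^p\le C\Lambda_0^{|p-2|}$ by Lemma 5.1. Moreover, $g=0$ on $\{v\ge\sigma\}$ and $g=\frac14$ on $\{v<\ell\}$. The Poincaré and Hölder inequalities give
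$$|B_1\cap\{v<\ell\}|\le4\int_{B_1}g\le\frac C\sigma\int_{B_1}|\nabla g|\le\frac C\sigma\,\Lambda_0^{|p-2|/p}J^{-1/p'}.$$
Fix $J$ so that the right side is at most $c_0\Lambda_0^{-\lambda}$. Lemma 5.2 then gives $v\ge\ell/2$ in $B_{1/2}$.

In cases (i) and (iii) we have $v\ge d:=\ell(\ell/3)^N/(8N^2)$ in $B_{1/2}$. Because $\varphi(\cdot;\theta)$ is affine, $\varphi(\cdot;\theta)\ge d$ on all of $G_{1/2}$. Since $\varphi(u_*;\theta)=0$ and $|\theta|\le1$, it follows that $\operatorname{dist}(u_*,G_{1/2})\ge d$. ∎

**Theorem 5.4.** *Let $n\ge2$, $N\ge1$ and $(n-1)|p-2|<p$. Every weak solution of (1.2) is locally Hölder continuous. If $B_{8R}\Subset\Omega$, then*
$$R^\alpha[u]_{C^\alpha(B_R)}\le C\Big(R^{-n}\int_{B_{8R}}|u|^p\Big)^{1/p},$$
*where $\alpha>0$ and $C$ depend only on $n,N,p,L$.*

*Proof.* Suppose that $B_2\Subset\Omega$ and $\operatorname{diam}G_2\le1$, and put $r_j=2\cdot4^{-j}$. If $\operatorname{diam}G_{r_i}>\frac12$, then Lemma 5.3, rescaled in $x$, provides for each $j<i$ a point $y_j\in G_{r_j}$ with $\operatorname{dist}(y_j,G_{r_{j+1}})\ge d$. The hulls are nested, so these points are $d$-separated in a set of diameter at most $1$. Hence $i\le(1+2/d)^N$.

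Fix an integer $i_0>(1+2/d)^N$. The class of systems (1.2) is invariant under translations, dilations and multiplication of $u$ by constants. Therefore
$$\operatorname{diam}G_{4^{-i_0}r}\le\tfrac12\operatorname{diam}G_r$$
for balls with any center that are compactly contained in $\Omega$. Iteration and Lemma 2.4 give the estimate with $\alpha=1/(2i_0)$. ∎

**Corollary 5.5.** *Weak solutions of (1.2) are locally Hölder continuous for all $p>1$ if $n=2$, and for all $p>4/3$ if $n=3$.*

*Proof.* Theorem 5.4 covers every $p>1$ when $n=2$, and $4/3<p<4$ when $n=3$. Morrey's embedding covers $p>3$ when $n=3$. ∎

**Remark (Liouville property).** Letting $R\to\infty$ in Theorems 4.3 and 5.4 shows that bounded entire solutions are constant. This holds for (1.1) with $f=0$ and all exponents, and for (1.2) when $(n-1)|p-2|<p$.

## 6. Conclusions

We have used the GQL representation of the range of a solution to prove oscillation decay for degenerate and singular systems. In the nonlocal case, long-range interactions improve the linear constraints in every direction. This gives interior Hölder continuity for the fractional $p$-Laplace system with measurable kernel, and for locally bounded solutions of its parabolic version, with no restriction on $n,N,s,p$. In the local case it is enough to improve one well-chosen constraint at each scale, and such a choice exists when $(n-1)|p-2|<p$.

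Our nonlocal estimates are not uniform as $s\to1$, so they give no information about (1.2). Whether solutions of (1.2) are continuous for every ellipticity ratio when $(n-1)|p-2|\ge p$ and $p<n$ is left open.

## Appendix A. Proof of Lemma 2.4

We use the radial truncation of [1]. By scaling, assume that $R=1$, $\operatorname{Tail}(u;1)\le1$, $|f|\le1$ and $\int_{B_1}|u|^p\le\epsilon\le1$. It suffices to show that $|u|\le2$ in $B_{1/2}$ when $\epsilon$ is small. Put
$$\ell_j=2-2^{-j},\qquad r_j=\tfrac12+2^{-j-1},\qquad U_j=(|u|-\ell_j)_+,\qquad Y_j=\int_{B_{r_j}}U_j^p.$$
Let $\ell=(\ell_j+\ell_{j+1})/2$ and $\rho=(1-\ell/|u|)_+$. Then
$$1\le|u|\le2^{j+4}U_j\ \text{ on }\{\rho>0\},\qquad\rho\ge2^{-j-3}\ \text{ on }\{U_{j+1}>0\}.\tag{A.1}$$
Let $\eta$ be a cutoff between $B_{r_{j+1}}$ and $B_{(r_j+r_{j+1})/2}$. Since $\rho u$ is a Lipschitz function of $u$, we may test with $\eta^p\rho u$. Below, $b>1$ denotes a constant independent of $j$.

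For (1.2), the factor $\rho$ is nondecreasing in $|u|$, so $\sum_iA\nabla u^i\cdot\nabla(\rho u^i)\ge L^{-1}\rho|\nabla u|^2$. Young's inequality and (A.1) give
$$\int\eta^p\rho|\nabla u|^p\le C\int\rho|u|^p|\nabla\eta|^p\le Cb^jY_j.$$

For (1.1), the same monotonicity gives
$$[\![u]\!]\cdot[\![\rho u]\!]=\tfrac12\big(\rho(x)+\rho(y)\big)|[\![u]\!]|^2+\tfrac12[\![\rho]\!][\![|u|^2]\!]\ge\tfrac12\bar\rho\,|[\![u]\!]|^2.$$
For $x,y\in B_{r_j}$, Young's inequality therefore yields
$$w[\![u]\!]\cdot[\![\eta^p\rho u]\!]\ge\tfrac14\bar\eta^p\bar\rho\,|[\![u]\!]|^p-C\big((\rho|u|^p)(x)+(\rho|u|^p)(y)\big)|[\![\eta]\!]|^p.$$
For $x\in\operatorname{supp}\eta$ and $y\notin B_{r_j}$ we have $k\le Cb^j(1+|y|)^{-n-sp}$ and
$$w[\![u]\!]\cdot u(x)\ge-(2|u(y)|)^{p-1}|u(x)|,$$
because the left side is nonnegative when $|u(y)|\le|u(x)|$. By (A.1), these pairs and the source term contribute an error of at most $Cb^jY_j$. Hence
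$$\iint_{B_{r_{j+1}}\times B_{r_{j+1}}}\bar\rho\,|[\![u]\!]|^pk\,dx\,dy\le Cb^jY_j.$$

In both cases, (A.1) now shows that $\|U_{j+1}\|^p_{W^{s,p}(B_{r_{j+1}})}\le Cb^jY_j$, with $s=1$ for (1.2). Also $|B_{r_{j+1}}\cap\{U_{j+1}>0\}|\le Cb^jY_j$. By (T3) and Hölder's inequality, $Y_{j+1}\le Cb^jY_j^{2-1/\kappa}$. Since $Y_0\le\epsilon$, (T2) gives $Y_j\to0$ for small $\epsilon$. ∎
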